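\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\Dh}{\mathrm{DH}}
\newcommand{\tbeta}{\tilde{\beta}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
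\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{A short construction of the K\"ahler--Ricci soliton degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Blum, Liu, Xu and Zhuang that every log Fano pair degenerates in two steps to a reduced uniformly Ding stable triple. The main point is that every filtration is dominated by a special valuation whose graded ring is generated in a fixed degree. Neither higher rank finite generation nor the boundedness of complements is used.
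\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

The ground field $\bk$ is algebraically closed and has characteristic zero.

\section{Introduction}

The K\"ahler--Ricci flow on a Fano manifold converges to a K\"ahler--Ricci soliton on a possibly singular Fano variety. This is the Hamilton--Tian Conjecture, settled in \cite{TZ16,Bam18,CW20}. The limit is reached by two algebraic degenerations \cite{CSW18}, the first of which optimizes the $H$-functional \cite{DS20}. Han and Li \cite{HL24} recast this picture as a minimization problem for a function $\tbeta$ of valuations, which makes sense on singular varieties, and they proved that both degenerations are unique. Their existence is the following theorem of Blum, Liu, Xu and Zhuang. The purpose of this note is to give it a simpler proof.

\begin{thm}[{\cite[Theorem 1.1]{BLXZ23}}]\label{t:main}
Every log Fano pair $(X,\Delta)$ degenerates in two steps to a triple $(Y,\Delta_Y,\xi_Y)$ that is K-polystable and reduced uniformly Ding stable. When $\bk=\bC$, this triple carries a K\"ahler--Ricci soliton.
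\end{thm}

The second step is an equivariant special test configuration. The first step, and the relation between the two stability conditions, are described by the next two results of \cite{BLXZ23}, which we also reprove.

\begin{thm}\label{t:fg}
Let $(X,\Delta)$ be a log Fano pair with anticanonical ring $R$. Exactly one valuation $v$ minimizes $\tbeta$. The ring $\gr_vR$ is finitely generated, and the induced triple $(X_0,\Delta_0,\xi_v)$, where $X_0=\Proj\gr_vR$, is K-semistable.
\end{thm}

\begin{thm}\label{t:ytd}
A K-polystable triple $(X,\Delta,\xi)$ is reduced uniformly Ding stable. Conversely, a reduced uniformly Ding stable triple is K-polystable with respect to a maximal torus.
\end{thm}

All three are deduced from one statement, which appears to be new. It is a uniform version of the Li--Xu reduction to special test configurations \cite{LX14}. The notation is explained in Sections \ref{s:prelim} and \ref{s:special}.

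\begin{thm}[see Theorem \ref{t:dom}]\label{t:introdom}
Let $(X,\Delta)$ be a log Fano pair with an action of a torus $\bT$, and let $c>0$ be a small rational number. There is an integer $d$ such that every $\bT$-invariant filtration $\cF$ is dominated by a $\bT$-invariant special valuation $u$ that is generated in degree $d$ and satisfies
\[
A(u)-c\,\bfE(u)\le \bfL(\cF)-c\,\bfE(\cF).
\]
\end{thm}

Numerically, the special valuations generated in degree $d$ fill out finitely many polyhedral cones. So Theorem \ref{t:introdom} makes the existence questions above finite dimensional.

\begin{rem}
The earlier proofs known to us go the other way round. One first finds a quasi-monomial minimizer, using the boundedness of complements \cite{Bir19} and the invariance of log plurigenera. One then shows, using ACC theorems, that it is an lc place of a special complement. Finally one applies the higher rank finite generation theorem of \cite{LXZ22}. That theorem now has simpler proofs, due to Xu--Zhuang \cite{XZ25} and Chen \cite{Che25}, but these leave the first two steps in place. See \cite{Qi26} for a survey and \cite{HMQWZ26} for an extension to fibrations.

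Here none of the three steps is needed. We prove finite generation only for divisors computing a log canonical threshold, and the minimizer appears as a point of a closed Gr\"obner cone. We also do without convexity along geodesics, and we quote no boundedness theorem for Fano varieties. The input from birational geometry is listed in Section \ref{ss:bir}. Its deepest item is \cite{BCHM10}.
\end{rem}

\begin{rem}\label{r:quoted}
As in \cite{BLXZ23}, the soliton is supplied by the analytic theorem of Han and Li (Theorem \ref{t:HL}), and the torus is part of the data of a triple. Our construction equips $Y$ with a maximal torus. Two earlier results complement this; we neither use nor reprove them. First, a K-semistable triple has a unique K-polystable degeneration \cite[Theorem 1.3]{HL24}. Combined with Theorem \ref{t:fg} and the first half of Theorem \ref{t:ytd}, which holds for any torus, this gives Theorem \ref{t:main} for the torus generated by $\xi_Y$ as well. Second, a triple with a soliton is K-polystable for every choice of torus \cite[Theorem 1.5]{BWN14}; see \cite[Remark 5.10]{BLXZ23} for the algebraic counterpart. We do not discuss the results on moduli in \cite[Section 6]{BLXZ23}.
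\end{rem}

\subsection{Outline of the proof}

Step 1: Given $\cF$ and a large $m$, we minimize $A-c\,\bfE_m$ among the valuations that are at least $\cF$ in degree $m$. This is a log canonical threshold on the affine cone, so there is a divisorial minimizer $u$, and $\gr_uR$ is finitely generated. Minimality implies that on the central fibre of $u$ no section of \emph{bounded} degree is very singular (Section \ref{ss:dom}). We use the basis type divisors of \cite{FO18,BJ20}, and the device from \cite{AZ22,LXZ22} of adapting a basis to the powers of a given section. The idea of bounding degenerations through the $\alpha$-invariants of their central fibres is found in \cite{BLZ22,LXZ22}.

Step 2: We show that this finite amount of information already bounds the central fibre. A Jacobian shows that it is klt, and a dimension count on cyclic covers bounds its Cartier index (Sections \ref{ss:index} and \ref{ss:crit}). When the full $\alpha$-invariant is bounded below, such bounds are known by \cite{Jia20}, or by \cite{Liu18,BJ20,XZ21}. Those results do not apply here, since only finitely many degrees are under control.

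Step 3: We work on finitely many Gr\"obner cones. On each cone $\tbeta$ is continuous, which gives the minimizer. On each cone the weighted Ding invariant is linear and the reduced norm is convex, which gives uniform stability. The remaining arguments adapt known ones: the composition of degenerations comes from \cite{LX18,LWX21,HL24}, and the proof of uniqueness comes from \cite{HL24}.

\section{Preliminaries}\label{s:prelim}

\noindent{\bf Notation and Conventions:} Our terminology for pairs is that of \cite{KM98,Kol13}. We fix a log Fano pair $(X,\Delta)$ of dimension $n\ge1$, that is, a projective klt pair with rational boundary and $-K_X-\Delta$ ample. We let $\bT\subset\Aut(X,\Delta)$ be a torus, possibly trivial, with weight lattice $M$ and coweight lattice $N$. Choose $r$ such that $-r(K_X+\Delta)$ is a very ample Cartier divisor, and put
\[
R=\bigoplus_{m\in r\bN}R_m,\qquad R_m=H^0(X,-m(K_X+\Delta)),\qquad N_m=\dim R_m .
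\]
All degrees lie in $r\bN$, and $R^{(d)}=\bigoplus_j R_{jd}$. Limits in $m$ are taken over sufficiently divisible $m$. Valuations on $X$ are real and trivial on $\bk$, and the trivial valuation is allowed. The log discrepancy $A_{X,\Delta}$ is a lower semicontinuous function of the valuation \cite{JM12}.

\subsection{Filtrations}

A \emph{filtration} $\cF$ consists of functions $\cF\colon R_m\to\bR\cup\{+\infty\}$, for sufficiently divisible $m$, such that each set $\{\cF\ge\la\}$ is a subspace, $\cF(ss')\ge\cF(s)+\cF(s')$, and $|\cF(s)|\le Cm$ for all nonzero $s\in R_m$ and some constant $C$. A basis of $R_m$ is \emph{compatible} with $\cF$ if each subspace $\{\cF\ge\la\}$ is spanned by a part of it. A compatible basis of a subspace extends to one of $R_m$, and any two filtrations have a common compatible basis. We write $\cF+\tau$ for the translation $s\mapsto\cF(s)+m\tau$, and $\cF\ge\tau$ means that $\cF(s)\ge m\tau$ for all $s\in R_m$ and all $m$.

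A \emph{shifted valuation} is a function $u=v+\tau$, with $v$ a valuation on $X$ and $\tau\in\bR$. We set $A(u)=A_{X,\Delta}(v)+\tau$. Since the $\alpha$-invariant is positive \cite{BJ20}, we can fix $a\in(0,1]$ such that
\begin{equation}\label{e:alpha}
a\cdot u(s)\le mA(u)\qquad\text{for all shifted valuations }u\ge0\text{ and all }0\ne s\in R_m .
\end{equation}
In particular $u$ is a filtration when $A(u)<\infty$. The shifted valuations $u\ge0$ are exactly the $\bG_m$-invariant valuations centred on the cone $C=\Spec R$, and $A(u)$ is the log discrepancy with respect to the klt pair $(C,\Delta_C)$, where $\Delta_C$ is the cone over $\Delta$ (see \cite[Section 3.1]{Kol13} and \cite[Section 4]{BHJ17}).

Let $\cF$ be a $\bT$-invariant filtration, and let $(s_i)$ be a compatible basis of $R_m$ made of eigenvectors, with weights $\alpha_i$. Put
\[
\Dh_{\cF,m}=\frac1{N_m}\sum_i\delta_{(\alpha_i/m,\ \cF(s_i)/m)},\qquad \bfE_m(\cF)=\frac1{mN_m}\sum_i\cF(s_i).
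\]
For a basis that is not compatible, the last expression is at most $\bfE_m(\cF)$. The measures $\Dh_{\cF,m}$ converge weakly to a compactly supported probability measure $\Dh_\cF$ on $M_\bR\times\bR$ (see \cite{BC11} and \cite[Section 2]{HL24}). We denote the coordinates on this space by $(\alpha,\la)$. The first marginal does not depend on $\cF$, and its support is the moment polytope $P$, which has nonempty interior in $M_\bR$. The maximum of $\la$ on the support of $\Dh_\cF$ is $\la_{\max}(\cF)=\sup_{m,\,s\neq0}\cF(s)/m$. For $\eta\in N_\bR$, the \emph{twist} $\cF_\eta$ is the filtration with the same compatible eigenbases and $\cF_\eta(s_i)=\cF(s_i)+\langle\alpha_i,\eta\rangle$.

\begin{defn}
We say that $\cG$ \emph{dominates} $\cF$ if $\int\varphi\,d\Dh_\cG\ge\int\varphi\,d\Dh_\cF$ for every continuous function $\varphi$ on $P\times\bR$ that is nondecreasing in $\la$.
\end{defn}

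In this case $\la_{\max}(\cG_\eta)\ge\la_{\max}(\cF_\eta)$ for all $\eta$. To see this, take for $\varphi$ the positive part of $\la+\langle\alpha,\eta\rangle-\la_{\max}(\cG_\eta)$.

\subsection{Non-Archimedean functionals}

We set $\bfE(\cF)=\int\la\,d\Dh_\cF=\lim\bfE_m(\cF)$ and
\[
\bfL_m(\cF)=\inf\{A(u)\mid u\text{ is a shifted valuation and }u\ge\cF\text{ on }R_m\},\qquad \bfL(\cF)=\sup_m\bfL_m(\cF).
\]
Taking powers of sections gives $\bfL_m\le\bfL_{jm}$, so the supremum is a limit. This is the usual functional $\bfL^{\rm NA}$, with the log canonical threshold on $X\times\bA^1$ written as an infimum over $\bG_m$-invariant valuations. Clearly $\bfL(u)\le A(u)$. For $A(u)<\infty$ we define, following \cite{HL24},
\[
\tbeta(u)=A(u)+\log\int e^{-\la}\,d\Dh_u .
\]
This is invariant under translation and vanishes on the trivial valuation. Its infimum is denoted by $h(X,\Delta)$.

A \emph{triple} $(X,\Delta,\xi)$ consists of a log Fano pair, a torus $\bT$ as above, and a vector $\xi\in N_\bR$. Let $g(\alpha)$ be the multiple of $e^{-\langle\alpha,\xi\rangle}$ with $\int g\,d\Dh_\cF=1$, and put $\bfE_g(\cF)=\int\la\, g(\alpha)\,d\Dh_\cF$. The functionals
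\[
\bfD_g=\bfL-\bfE_g,\qquad \bfJ_g=\la_{\max}-\bfE_g\ge0,\qquad \bfJ_{g,\bT}(\cF)=\inf_{\eta\in N_\bR}\bfJ_g(\cF_\eta)
\]
are invariant under translation. So is $\beta_g(u)=A(u)-\bfE_g(u)$, and $\beta_g(u)\ge\bfD_g(u)$. With $\bar\alpha=\int\alpha\, g(\alpha)\,d\Dh_\cF$, which is an interior point of $P$ independent of $\cF$, we have
\begin{equation}\label{e:twist}
\bfJ_g(\cF_\eta)=\la_{\max}(\cF_\eta)-\bfE_g(\cF)-\langle\bar\alpha,\eta\rangle .
\end{equation}

These functionals are evaluated on a test configuration through its filtration. We use the definitions of \cite[Section 4.2]{BLXZ23}. The triple is \emph{K-semistable} if $\bfD_g\ge0$ on all normal $\bT$-equivariant test configurations. It is \emph{K-polystable} if moreover the weakly special ones with $\bfD_g=0$ are products. Here weakly special means that $(\cX,\Delta_\cX+\cX_0)$ is lc and the polarization is anticanonical. The triple is \emph{reduced uniformly Ding stable} if, after enlarging $\bT$ to a maximal torus, there is an $\eps>0$ with $\bfD_g\ge\eps\bfJ_{g,\bT}$ on all normal $\bT$-equivariant test configurations.

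\begin{thm}[\cite{HL23}]\label{t:HL}
Over $\bC$, a reduced uniformly Ding stable triple carries a K\"ahler--Ricci soliton.
\end{thm}

\subsection{Birational geometry}\label{ss:bir}

Besides equivariant resolution, Kawamata--Viehweg vanishing, and the cone and base point free theorems, we use the following facts.

\begin{enumerate}
\item[(B1)] In a $\bQ$-Gorenstein family of klt pairs, the log canonical threshold of an ideal or a $\bQ$-Cartier divisor along a section is constructible and lower semicontinuous. On a fixed projective pair, log canonicity is an open condition in a family of effective $\bQ$-Cartier divisors. See \cite{Amb16} and \cite[Section 9.5.D]{Laz04}.
\item[(B2)] If $(\cX,Z+B)$ is lc, with $Z$ a prime divisor, then the normalization of $Z$ with the different is lc. The pair is plt near $Z$ if and only if $Z$ is normal and is klt with the different \cite[Theorems 4.9 and 4.16]{Kol13}.
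\item[(B3)] If $E$ computes the log canonical threshold of a nonzero ideal on an affine klt pair $(\Spec R,B)$, then $\gr_{\ord_E}R$ is finitely generated. For a $\bQ$-factorial klt pair that is projective and birational over a variety $Z$, the minimal model program with scaling over $Z$ terminates. See \cite[Theorem 1.2, Corollaries 1.4.2 and 1.4.3]{BCHM10}.
\item[(B4)] There is an integer $b(n)$ such that $b(n)H$ is globally generated for every ample Cartier divisor $H$ on an $n$-dimensional log Fano pair \cite[Theorem 1.1]{Kol93}.
\end{enumerate}

\section{Special valuations}\label{s:special}

In this section we compute log discrepancies on degenerations, and we arrange special valuations in polyhedral cones. The material is largely standard (compare \cite{BHJ17,Fuj19,LX18,HL24}), but we need it in a precise form.

\subsection{Test configurations and Jacobians}\label{ss:tc}

For a shifted valuation $u$, the ring $\gr_uR$ is a domain. We write $\bar s\in\gr_uR$ for the initial form of $s$. This ring is finitely generated as soon as $\gr_uR^{(d)}$ is, because the sum of its pieces in each residue class modulo $d$ is isomorphic to an ideal of $\gr_uR^{(d)}$. For the same reason the choice of $r$ does not matter in Theorem \ref{t:fg}. We say that $u$ is \emph{generated in degree $d$} if $\gr_uR_d$ generates $\gr_uR^{(d)}$.

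Suppose that $\gr_uR$ is finitely generated, and put $X_u=\Proj\gr_uR$. Let $\Delta_u$ be obtained from $\Delta$ by replacing each component with the $(n-1)$-cycle defined by its initial ideal. We call $u$ a \emph{special valuation} if $X_u$ is normal and $(X_u,\Delta_u)$ is klt. If $u$ is $\bT$-invariant, then $\bT$ and the grading by the values of $u$ generate a torus $\bT_u\subset\Aut(X_u,\Delta_u)$ containing $\bT$. There are a real coweight $\xi_u$ of $\bT_u$ and a constant $\kappa$ such that
\begin{equation}\label{e:xi}
u(s)=\langle\alpha,\xi_u\rangle+\kappa m\qquad\text{whenever }\bar s\in\gr_uR_m\text{ has $\bT_u$-weight }\alpha .
\end{equation}

We call $u=v+\tau$ \emph{integral} if its values are integers and $v$ is divisorial or trivial, and \emph{rational} if a positive integer multiple of $u$ is integral. An integer valued $u$ with $\gr_uR$ finitely generated defines a normal test configuration
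\[
\cX=\Proj_{\bA^1}\bigoplus_{m,\ j\in\bZ}t^{-j}\{s\in R_m\mid u(s)\ge j\}
\]
with central fibre $X_u$. As $v$ is the restriction of $\ord_{X_u}$, such a $u$ is automatically integral \cite[Lemma 4.1]{BHJ17}. For $0\ne s\in R_m$, the section $\tilde s=t^{-u(s)}s$ restricts to $\bar s$ on $X_u$, and its divisor $D_s$ is the closure of $\dv(s)\times\bG_m$. Since $X_u$ is a principal prime divisor, we have $-(K_\cX+\Delta_\cX)\sim_\bQ\frac1mD_s$, which is $\bQ$-Cartier and ample. If $X_u$ is normal, then $\cX$ is smooth at the codimension one points of $X_u$. The different is then $\Delta_u$, and $\gr_uR$ is the anticanonical ring of $(X_u,\Delta_u)$ in sufficiently divisible degrees.

\begin{lem}\label{l:disc}
Let $u$ and $\cX$ be as above, and let $\omega$ be a $\bG_m$-invariant divisorial valuation on $\cX$, scaled so that $\omega(t)=1$. There is a rational shifted valuation $w\ge u$ such that
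\[
\omega(D_s)=w(s)-u(s)\ \text{ for all }s\neq 0,\qquad A_{\cX,\Delta_\cX+X_u}(\omega)=A(w)-A(u).
\]
If $u$ and $\omega$ are $\bT$-invariant, then so is $w$.
\end{lem}

\begin{proof}
By \cite[Section 4]{BHJ17}, $\omega$ is the Gauss extension $\sum f_jt^j\mapsto\min_j(v'(f_j)+j)$ of a rational valuation $v'$ on $X$, and
\begin{equation}\label{e:gauss}
A_{X\times\bA^1,\,B\times\bA^1+X\times0}(\omega)=A_{X,B}(v')
\end{equation}
for every $\bQ$-divisor $B$ with $K_X+B$ $\bQ$-Cartier. For $s\in R_m$ and $s'\in R_{m'}$, the quotient $\tilde s^{m'}/\tilde s'^{\,m}$ is a rational function. Hence $\tau'=\frac1m(\omega(D_s)+u(s)-v'(s))$ does not depend on $s$. We put $w=v'+\tau'$. This gives the first formula, and so $w\ge u$.

Now take $B=\Delta+\frac1m\dv(s)$, so that $K_X+B\sim_\bQ0$. By \eqref{e:gauss} for $\ord_{X_u}$, the crepant boundary on $\cX$ is $\Delta_\cX+\frac1mD_s+(1-A(u)+\frac1mu(s))X_u$. Thus \eqref{e:gauss} for $\omega$ reads
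\[
A_{\cX,\Delta_\cX+X_u}(\omega)-\tfrac1m\omega(D_s)+A(u)-\tfrac1mu(s)=A(w)-\tfrac1mw(s),
\]
which is the second formula.
\end{proof}

Let $s_0,\dots,s_n\in R_k$ be algebraically independent. Put
\[
\theta=\dlog\frac{s_1}{s_0}\wedge\dots\wedge\dlog\frac{s_n}{s_0},\qquad \Gamma=\dv(\theta)+\sum_{i=0}^n\dv(s_i)+\Delta .
\]
The poles of $\theta$ are simple and lie on $\sum\dv(s_i)$, so the \emph{Jacobian divisor} $\Gamma$ is effective. Therefore $r\Gamma=\dv(\psi)$ for some $\psi\in R_{r(n+1)k-r}$.

\begin{lem}\label{l:jac}
Every shifted valuation $u$ satisfies
\begin{equation}\label{e:jac}
A(u)\ge\sum_{i=0}^nu(s_i)-\frac1ru(\psi).
\end{equation}
For rational $u$, equality holds if and only if $\bar s_0,\dots,\bar s_n\in\gr_uR$ are algebraically independent. If in this case $u$ is also special, then their Jacobian divisor on $(X_u,\Delta_u)$ is $\frac1r\dv(\bar\psi)$.
\end{lem}

\begin{proof}
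Write $u=v+\tau$. The difference of the two sides of \eqref{e:jac} is $A_{X,-\dv(\theta)}(v)$. It is nonnegative because $\theta$ has at most simple poles on every normal model of $X$.

For the rest we may assume that $u$ is integral. The Gauss extension of $v$ is then the order along a divisor $F$ with uniformizer $t$. The functions $f_i=\tilde s_i/\tilde s_0$ are units along $F$, with residues $\bar s_i/\bar s_0$. By \eqref{e:gauss}, equality holds if and only if
\[
\dlog t\wedge\theta=\dlog t\wedge\dlog f_1\wedge\dots\wedge\dlog f_n
\]
has a pole along $F$. This says that the residue $\bigwedge_i\dlog(\bar s_i/\bar s_0)$ is nonzero, which is equivalent to algebraic independence. In the special case, the displayed form has divisor $\frac1rD_\psi-\sum D_{s_i}-\Delta_\cX-X_u$ on $\cX$. Taking its residue along $X_u$ gives the last claim.
\end{proof}

\subsection{Cones of special valuations}\label{ss:cones}

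Fix $d$ such that $R_d$ generates $R^{(d)}$. A $\bT$-eigenbasis $s_0,s_1,\dots$ of $R_d$ gives a presentation $R^{(d)}=S/I$, where $S$ is a polynomial ring in $N_d$ variables. A vector $\zeta\in\bR^{N_d}$ assigns weights to the variables, and so induces a quotient filtration $u_\zeta$ on $R^{(d)}$. Its graded ring is $S/\ini_\zeta I$, where $\ini_\zeta$ takes the terms of lowest weight. If $u$ is generated in degree $d$ and the basis is compatible with $u$, then $u=u_\zeta$ for $\zeta=(u(s_i))_i$. We refer to \cite{Stu96} for initial ideals.

Let $I'$ be either $I$ or the ideal in $S$ of a component of $\Delta$. Only finitely many monomial ideals have a given Hilbert function \cite{Mac01}. So there is an $e\ge(n+1)d$, independent of the basis, such that every homogeneous ideal with the Hilbert function of some $I'$ is generated in degrees at most $e$. Consider the hyperplanes $\langle\bfb-\bfb',\zeta\rangle=0$, where $\bfb\ne\bfb'$ are the exponents of two monomials of the same degree at most $e$. They divide $\bR^{N_d}$ into a finite fan of closed rational polyhedral cones. If $\zeta_0$ lies in the relative interior of a cone $\sigma$ of this fan, then
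\begin{equation}\label{e:init}
\ini_{\zeta_0}\ini_\zeta I'=\ini_{\zeta_0}I'\qquad\text{for all }\zeta\in\sigma,
\end{equation}
and this ideal does not depend on the choice of $\zeta_0$. Indeed, it is enough to check this in degrees at most $e$. There the left side is $\ini_{\zeta+\eps\zeta_0}I'$ for small $\eps>0$, and all points in the relative interior of $\sigma$ order the monomials in the same way.

\begin{lem}\label{l:cone}
Let $u=u_{\zeta_0}$ be a $\bT$-invariant special valuation generated in degree $d$. Let $\sigma$ be the cone containing $\zeta_0$ in its relative interior, and let $I_0$ be a monomial initial ideal of $\ini_{\zeta_0}I$. Number the basis so that $\bar s_0,\dots,\bar s_n\in\gr_uR$ are algebraically independent. Then the following hold for all $\zeta\in\sigma$.
\begin{enumerate}
\item The monomials $s^\bfb$ outside $I_0$ form a basis of $R^{(d)}$ compatible with $u_\zeta$, and $u_\zeta(s^\bfb)=\langle\bfb,\zeta\rangle$.
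\item The filtration $u_\zeta$ is a $\bT$-invariant special valuation generated in degree $d$.
\item Equality holds in \eqref{e:jac} for $u_\zeta$. The function $\zeta\mapsto A(u_\zeta)$ on $\sigma$ belongs to a finite set of linear functions that does not depend on $u$ or on the basis.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{e:init}, $I_0$ is an initial ideal of $\ini_\zeta I$. So the monomials outside $I_0$ form a basis of $S/\ini_\zeta I$, which gives (1).

Again by \eqref{e:init}, the domain $\gr_uR^{(d)}$ is an associated graded ring of $S/\ini_\zeta I$. The latter is therefore a domain, which means that $u_\zeta$ is a shifted valuation. To see that it is special, we may move $\zeta$ and $\zeta_0$ within the relative interiors of their cones, and so assume that $u_\zeta$ and $u_{\zeta_0}$ are integral. Passing to cycles commutes with flat limits, so $\zeta_0$ degenerates $(X_{u_\zeta},\Delta_{u_\zeta})$ to $(X_u,\Delta_u)$. Hence $X_{u_\zeta}$ and the total space of this degeneration are normal. By Section \ref{ss:tc}, the log canonical divisor of $(X_{u_\zeta},\Delta_{u_\zeta})$ is $\bQ$-linearly equivalent to a negative multiple of $\cO(1)$. The same is true on the total space, as the central fibre is integral. Now (B2) gives (2).

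By \eqref{e:init}, the initial forms of $s_0,\dots,s_n$ with respect to $u_\zeta$ are algebraically independent. Lemma \ref{l:jac} gives equality in \eqref{e:jac} for rational $\zeta\in\sigma$. By (1), $u_\zeta$ depends continuously on $\zeta$. Since $A$ is lower semicontinuous and \eqref{e:jac} always holds, equality holds on all of $\sigma$. Finally, $\psi^{d/r}$ is a linear combination of monomials outside $I_0$ of degree $(n+1)d-1\le e$. Thus $u_\zeta(\psi^{d/r})=\langle\bfb,\zeta\rangle$ on $\sigma$, where $\bfb$ is the exponent of one of them. This proves (3).
\end{proof}

The proof also shows that $(X_u,\Delta_u)$ is the central fibre of an integral special valuation. In particular it is a log Fano pair.

We call the data of $\sigma$, $I_0$, the $\bT$-weights $\alpha_i$ of the $s_i$, and the linear function in (3) a \emph{type}. \emph{For fixed $d$ there are only finitely many types.} By (1), for $\zeta\in\sigma$ the measure $\Dh_{u_\zeta,m}$ is the image under
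\begin{equation}\label{e:push}
x\longmapsto\Big(\sum_i x_i\alpha_i,\ \langle x,\zeta\rangle\Big)
\end{equation}
of the uniform probability measure $\rho_m$ on the points $\bfb/m$, where $s^\bfb\in R_m$ runs over the monomials outside $I_0$. Hence $\Dh_{u_\zeta}$ is the image under \eqref{e:push} of any weak limit point of the $\rho_m$. It depends only on the type and on $\zeta$, and it is continuous in $\zeta$. Moreover, if $\zeta_m\to\zeta$ in $\sigma$, then $\Dh_{u_{\zeta_m},m}\to\Dh_{u_\zeta}$.

\begin{lem}\label{l:compose}
Let $u$ be a $\bT$-invariant special valuation of $(X,\Delta)$, and let $w$ be a $\bT_u$-invariant special valuation of $(X_u,\Delta_u)$. For $0<\eps\ll1$ there is a $\bT$-invariant special valuation $u^\eps$ of $(X,\Delta)$, with the same central fibre as $w$, such that
\[
A(u^\eps)=A(u)+\eps A(w)\qquad\text{and}\qquad u^\eps(f_i)=u(f_i)+\eps w(\bar f_i).
\]
Here $m$ is sufficiently divisible, $(f_i)$ is a $\bT$-eigenbasis of $R_m$ compatible with $u$ and $u^\eps$, and its initial forms $(\bar f_i)$ are a $\bT_u$-eigenbasis of $\gr_uR_m$ compatible with $w$.
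\end{lem}

\begin{proof}
Take $d$ sufficiently divisible. Lift a $\bT_u$-eigenbasis $(\bar s_i)$ of $\gr_uR_d$ compatible with $w$ to a $\bT$-eigenbasis $(s_i)$ of $R_d$. Put $\zeta=(u(s_i))_i$, $\zeta'=(w(\bar s_i))_i$ and $u^\eps=u_{\zeta+\eps\zeta'}$. For small $\eps$, the points $\zeta+\eps\zeta'$ lie in the relative interior of a single cone, this cone contains $\zeta$, and $\ini_{\zeta+\eps\zeta'}I'=\ini_{\zeta'}\ini_\zeta I'$. So $u^\eps$ is special and has the same central fibre as $w$. The monomials of Lemma \ref{l:cone}(1) form the required bases.

Number the $s_i$ so that $s_0,\dots,s_n$ have algebraically independent images in $\gr_w\gr_uR^{(d)}$. The Jacobian divisor of $\bar s_0,\dots,\bar s_n$ on $X_u$ is $\frac1r\dv(\bar\psi)$. This follows from Lemma \ref{l:jac} after moving $\zeta$ to a rational point in the relative interior of its own cone, which changes neither $X_u$ nor the initial form of $\psi^{d/r}$. Expanding $\psi^{d/r}$ in the monomial basis gives $u^\eps(\psi^{d/r})=u(\psi^{d/r})+\eps w(\bar\psi^{d/r})$ for small $\eps$. The formula for $A(u^\eps)$ now follows from Lemma \ref{l:cone}(3), applied to $u^\eps$, $u$ and $w$.
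\end{proof}

\section{Boundedness}\label{s:bounded}

In this section we prove Theorem \ref{t:introdom}. We begin with a bound on the Cartier index that uses only finitely many linear systems.

\subsection{The Cartier index}\label{ss:index}

\begin{lem}\label{l:index}
Let $(Z,B)$ be a klt pair of dimension $n$, let $H$ be a $\bQ$-Cartier Weil divisor on $Z$, and let $\ell$ and $\mu$ be positive integers. Suppose that there are finite dimensional subspaces $V_j\subset H^0(Z,jH)$, for $1\le j\le\ell$, such that
\[
\sum_{j=1}^\ell\dim V_j>\binom{\mu+n-1}{n}\qquad\text{and}\qquad\lct(Z,B;\dv(f)+jH)>\frac n\mu\quad\text{for all }0\ne f\in V_j .
\]
Then $\ell!\,H$ is Cartier.
\end{lem}

The proof specializes sections that are very singular at a moving smooth point, an idea of Angehrn and Siu \cite{AS95}.

\begin{proof}
Let $\pi\colon Y\to Z$ be a log resolution, let $F\subset Y$ be a prime divisor, and let $q$ be the denominator of the coefficient of $F$ in $\pi^*H$. We claim that $q\le\ell$. Suppose not.

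Choose an affine open set $U$ meeting $\pi(F)$ on which $pH=\dv(h)$ for some $p>0$. Let $U'$ and $Y'$ be the normalizations of $U$ and $\pi^{-1}(U)$ in the cyclic extension $\bk(Z)(y)$, where $y^p=h$. Since $H$ is integral, $U'\to U$ is \'etale in codimension one. So the pullback $(U',B')$ of $(U,B)$ is klt, and pulling back preserves log canonical thresholds \cite[Proposition 5.20]{KM98}. Let $F'\subset Y'$ be a prime divisor over $F$. A generator $\iota$ of its inertia group fixes $F'$ pointwise and multiplies $y$ by a primitive $q$-th root of unity. As $q>\ell$, the subspaces $y^jV_j\subset\cO(U')$ belong to distinct eigenvalues of $\iota$. Let $W$ be their direct sum. By assumption, \emph{every eigenvector of $\iota$ in $W$ has log canonical threshold greater than $n/\mu$ on $(U',B')$.}

For a general point $x\in U'$, the subspace $W_x=\{f\in W\mid\mult_xf\ge\mu\}$ is nonzero by the dimension count, and its nonzero elements have threshold at most $n/\mu$ at $x$. The assignment $x\mapsto W_x$ is an $\iota$-equivariant rational map from $Y'$ to a Grassmannian of $W$. Since $Y'$ is normal, it is defined at a general point of $F'$. That point is fixed by $\iota$, so the corresponding subspace is $\iota$-invariant and contains an eigenvector. By (B1), this eigenvector has threshold at most $n/\mu$. This contradiction proves the claim.

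Thus $L=\pi^*(\ell!\,H)$ is integral, hence Cartier. It descends to $Z$ by a standard argument. Let $B_Y$ be the strict transform of $B$ plus $1-\eps$ times the reduced exceptional divisor, where $0<\eps\ll1$. By (B3) and the negativity lemma, a $(K_Y+B_Y)$-MMP over $Z$ ends with a small birational morphism $Z'\to Z$. Every step is $L$-trivial, so $L$ remains Cartier \cite[Theorem 3.25]{KM98}. By the base point free theorem for $Z'\to Z$ \cite[Theorem 3.24]{KM98}, every sufficiently large multiple of $L$ is pulled back from a Cartier divisor on $Z$. Taking two consecutive multiples, we see that $\ell!\,H$ is Cartier.
\end{proof}

\subsection{A criterion in bounded degree}\label{ss:crit}

\begin{prop}\label{p:crit}
For every rational $\gamma\in(0,a)$ there are $k_1,d\in r\bN$ with the following property. Let $u$ be a $\bT$-invariant rational shifted valuation with $\gr_uR$ finitely generated. Suppose that
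\begin{equation}\label{e:star}
A(w)-A(u)\ge\frac\gamma k\big(w(s)-u(s)\big)
\end{equation}
for all $\bT$-invariant rational shifted valuations $w\ge u$ and all nonzero $s\in R_k$ with $0<k\le k_1$. Then $u$ is special and generated in degree $d$.
\end{prop}

\begin{proof}
Since $N_k$ grows like $k^n$, we can choose first $k_0\in r\bN$ and then $\ell\ge(n+1)k_0$ such that
\begin{equation}\label{e:const}
N_{k_0}>\binom{\lfloor nk_0/\gamma\rfloor+n-1}{n-1},\qquad \sum_{j=1}^\ell N_{jr}>\binom{\mu+n-1}{n},\quad\text{where }\mu=\Big\lfloor\frac{n\ell r}\gamma\Big\rfloor+1 .
\end{equation}
Put $k_1=\ell r$ and $d=rn\,b(n)\,\ell!$. After scaling we may assume that $u$ is integral. Let $\cX$ be its test configuration, let $Z$ be the normalization of $X_u$, and let $B$ be the different on $Z$.

\smallskip
\noindent\emph{Step 1. The pair $(Z,B+\frac\gamma k\dv f)$ is lc for all nonzero $f\in\gr_uR_k$ with $0<k\le k_1$.}

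Let $s\in R_k$ be a $\bT$-eigenvector. Then $(\cX,\Delta_\cX+X_u+\frac\gamma kD_s)$ is lc. Over $t\ne0$ this follows from \eqref{e:alpha}. For the divisors over $t=0$ on a $\bT\times\bG_m$-equivariant log resolution, it follows from Lemma \ref{l:disc} and \eqref{e:star}. By (B2), the claim holds for $f=\bar s$, that is, for every eigenvector of $\bT\times\bG_m$. The locus in $\bP(\gr_uR_k)$ where it fails is closed by (B1) and invariant. It contains no fixed point, so it is empty.

\smallskip
\noindent\emph{Step 2. Some $s_0,\dots,s_n\in R_{k_0}$ have algebraically independent initial forms.}

Otherwise the rational map on $Z$ given by $\gr_uR_{k_0}$ has image of dimension less than $n$. Vanishing to order greater than $nk_0/\gamma$ at a general point of the image then imposes fewer than $N_{k_0}$ conditions, by \eqref{e:const}. So some nonzero $f$ has multiplicity greater than $nk_0/\gamma$ at a smooth point of $Z\setminus B$. This contradicts Step 1.

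\smallskip
\noindent\emph{Step 3. The valuation $u$ is special.}

Consider a divisor of log discrepancy zero on an equivariant log resolution of the lc pair $(\cX,\Delta_\cX+X_u)$. It lies over $t=0$. Let $\omega$ and $w$ be the valuations attached to it by Lemma \ref{l:disc}. Then $A(w)=A(u)$, so \eqref{e:star} shows that $w=u$ in degrees at most $k_1$. This applies to $s_0,\dots,s_n$ and to their Jacobian section $\psi$. By Lemma \ref{l:jac}, equality holds in \eqref{e:jac} for $u$, hence also for $w$. By the same lemma, the initial forms of the $s_i$ with respect to $w$ are algebraically independent. As $w(s_i)=u(s_i)$ and $\omega$ is a Gauss extension, this means that no nonzero homogeneous polynomial in $\tilde s_0,\dots,\tilde s_n$ vanishes on the centre of $\omega$. The centre therefore has dimension $n$, and our divisor is $X_u$. So $(\cX,\Delta_\cX+X_u)$ is plt. By (B2), $u$ is special and $(Z,B)=(X_u,\Delta_u)$.

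\smallskip
\noindent\emph{Step 4. The valuation $u$ is generated in degree $d$.}

Take $0\ne s\in R_r$ and put $H=D_s|_Z\sim_\bQ-r(K_Z+B)$. This is an integral divisor, because $\cX$ is smooth at the codimension one points of $Z$. The map $f\mapsto f/\bar s^j$ embeds $\gr_uR_{jr}$ in $H^0(Z,jH)$. We have $\gamma/k_1>n/\mu$, so Step 1, \eqref{e:const} and Lemma \ref{l:index} show that $\ell!\,H$ is Cartier. By (B4), $L=b(n)\,\ell!\,H$ is globally generated.

By vanishing, $H^i(Z,jL)=0$ for $i>0$ and $j\ge0$. Castelnuovo--Mumford regularity \cite[Theorem 1.8.5]{Laz04} then shows that the section ring of $nL$ is generated in degree one. It contains $\gr_uR^{(d)}$, with equality in sufficiently divisible degrees. By vanishing on $X$ and on $Z$, both Hilbert functions are polynomials. So the two rings coincide.
\end{proof}

\subsection{Dominating a filtration}\label{ss:dom}

\begin{thm}\label{t:dom}
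Fix a rational number $c\in(0,a/2]$. There is a $d$ such that every $\bT$-invariant filtration $\cF\ge1$ is dominated by a $\bT$-invariant special valuation $u\ge0$, generated in degree $d$, with
\[
\tfrac12A(u)\le A(u)-c\,\bfE(u)\le\bfL(\cF)-c\,\bfE(\cF).
\]
\end{thm}

Theorem \ref{t:introdom} follows by translation.

\begin{proof}
Let $k_1$ and $d$ be given by Proposition \ref{p:crit} for $\gamma=2^{-n-2}c$. Let $m$ be so divisible that $2k$ divides $m$ for all $0<k\le k_1$, and so large that $N_{m/2}\ge2^{-n-1}N_m$.

\smallskip
\noindent\emph{Step 1. A minimization problem.}

Choose a $\bT$-eigenbasis $(e_i)$ of $R_m$ compatible with $\cF$. Put $\chi_i=\lceil\cF(e_i)\rceil$ and $q=\prod\chi_i$, and let $\fa\subset R$ be the ideal generated by the $e_i^{q/\chi_i}$. For any $\bT$-eigenbasis $(f_i)$ of $R_m$, consider the divisor $D=\frac1{mN_m}\sum\dv(f_i)$ on the cone $C$. By \eqref{e:alpha} the pair $(C,\Delta_C+cD)$ is klt, and
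\[
q\cdot\lct(C,\Delta_C+cD;\fa)=\min\{A(w)-c\,w(D)\mid w(e_i)\ge\chi_i\text{ for all }i\},
\]
where $w$ runs over shifted valuations. By (B1), this number takes finitely many values as the basis varies. Choose $D$ for which it is smallest. The minimum is attained by a rational multiple $u_m$ of a divisor on a $\bT\times\bG_m$-equivariant log resolution. Thus $u_m\geq 0$ is a $\bT$-invariant rational shifted valuation, $u_m\ge\cF$ on $R_m$, and $\gr_{u_m}R$ is finitely generated by (B3).

For $\bT$-invariant $w$, the maximum of $w(D)$ over all eigenbases is $\bfE_m(w)$. Hence
\begin{equation}\label{e:min}
A(u_m)-c\,\bfE_m(u_m)\le A(w)-c\,\bfE_m(w)\qquad\text{for all $\bT$-invariant }w\ge u_m .
\end{equation}
If $w$ is any shifted valuation with $w\ge\cF$ on $R_m$, then $(1+\frac1m)w(e_i)\ge\chi_i$, because $\cF\ge1$. Using the basis $(e_i)$ and taking the infimum over $w$, we obtain the second of the inequalities
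\begin{equation}\label{e:upper}
\tfrac12A(u_m)\le A(u_m)-c\,\bfE_m(u_m)\le\big(1+\tfrac1m\big)\big(\bfL(\cF)-c\,\bfE_m(\cF)\big).
\end{equation}
The first follows from \eqref{e:alpha}.

\smallskip
\noindent\emph{Step 2. The minimizer is special and generated in degree $d$.}

Let $w\ge u_m$ be $\bT$-invariant, and let $0\ne s\in R_k$ with $0<k\le k_1$. On the subspace $s^{m/2k}R_{m/2}$ of $R_m$ we have $w-u_m\ge\frac m{2k}(w(s)-u_m(s))$. Extend a basis of this subspace compatible with $u_m$ to a basis of $R_m$ compatible with $u_m$. Summing over it gives
\[
\bfE_m(w)-\bfE_m(u_m)\ge\frac{N_{m/2}}{2N_m}\cdot\frac{w(s)-u_m(s)}k\ge 2^{-n-2}\cdot\frac{w(s)-u_m(s)}k .
\]
Together with \eqref{e:min} this is \eqref{e:star}, so Proposition \ref{p:crit} applies.

\smallskip
\noindent\emph{Step 3. Passing to the limit.}

Write $u_m=u_{\zeta_m}$ with respect to a compatible eigenbasis of $R_d$. By \eqref{e:upper} and \eqref{e:alpha}, the vectors $\zeta_m$ are bounded. After passing to a subsequence, all the $u_m$ have the same type, and the $\zeta_m$ converge to a point $\zeta$ of its cone. Let $u=u_\zeta$, formed with the basis of any one member of the subsequence. By Lemma \ref{l:cone} and the discussion after it, $u\ge0$ is special and generated in degree $d$, and
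\[
A(u_m)\to A(u),\qquad\Dh_{u_m,m}\to\Dh_u .
\]
Since $u_m\ge\cF$ on each weight space of $R_m$, we have $\int\varphi\,d\Dh_{u_m,m}\ge\int\varphi\,d\Dh_{\cF,m}$ whenever $\varphi$ is nondecreasing in $\la$. In the limit, $u$ dominates $\cF$, and \eqref{e:upper} gives the stated inequalities.
\end{proof}

\section{Weighted stability}\label{s:weighted}

In this section we fix a triple $(X,\Delta,\xi)$ with torus $\bT$. Theorem \ref{t:ytd} will follow from the next criterion.

\begin{prop}\label{p:stab}
Assume that $\beta_g(u)\ge0$ for every $\bT$-invariant integral special valuation $u$.
\begin{enumerate}
\item Then $\bfD_g(\cF)\ge0$ for every $\bT$-invariant filtration $\cF$.
\item Assume also that $\bfJ_{g,\bT}(u)=0$ for every such $u$ with $\beta_g(u)=0$. Then there is an $\eps>0$ such that $\bfD_g(\cF)\ge\eps\bfJ_{g,\bT}(\cF)$ for every $\bT$-invariant filtration $\cF$.
\end{enumerate}
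\end{prop}

\begin{proof}
Choose a rational $c>0$ with $2c\le a$ and $2c\le\min_Pg$, and let $d$ be given by Theorem \ref{t:dom}. We may assume that $\cF\ge1$. Let $u$ be the special valuation provided by that theorem. For $0\le\eps\le\frac12$, the function $((1-\eps)g(\alpha)-c)\la$ is nondecreasing in $\la$. Therefore
\[
A(u)-(1-\eps)\bfE_g(u)\le\bfL(\cF)-(1-\eps)\bfE_g(\cF).
\]
We also have $\la_{\max}(u_\eta)\ge\la_{\max}(\cF_\eta)$ for all $\eta$. Using \eqref{e:twist} and taking the supremum over $\eta$, we get
\[
\beta_g(u)-\eps\bfJ_{g,\bT}(u)\le\bfD_g(\cF)-\eps\bfJ_{g,\bT}(\cF).
\]
It remains to make the left side nonnegative for all $\bT$-invariant special $u$ generated in degree $d$, with $\eps=0$ in case (1) and with a fixed $\eps>0$ in case (2).

For $u=u_\zeta$, the left side depends only on the type and on $\zeta$. So it suffices to treat one cone $\sigma$ of each type, with one basis. By Lemma \ref{l:cone}(3) and \eqref{e:push}, $\beta_g(u_\zeta)$ is linear on $\sigma$. By \eqref{e:push} and \eqref{e:twist}, $\bfJ_g((u_\zeta)_\eta)$ is a maximum of linear functions of $(\zeta,\eta)$. Hence $\bfJ_{g,\bT}(u_\zeta)$ is positively homogeneous and subadditive in $\zeta$. It is therefore enough to check the inequality on finitely many generators of $\sigma$, which we choose so that they give integral valuations. On each of these it holds by assumption, in case (2) for all small $\eps>0$.
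\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ytd}]
K-polystability is preserved when the torus is enlarged, so we may assume that $\bT$ is maximal.

Suppose that the triple is K-polystable, and let $u$ be a $\bT$-invariant integral special valuation. Then $\beta_g(u)\ge\bfD_g(u)\ge0$. If $\beta_g(u)=0$, the test configuration of $u$ is a product. Thus $u$ is a translation of the weight filtration of a one-parameter subgroup $\rho$ of $\Aut(X,\Delta)$. The stabilizer of $u$ in $\Aut(X,\Delta)$ contains $\rho$ and has $\bT$ as a maximal torus. After conjugating $\rho$ within this stabilizer, we may assume that it lies in $\bT$. Hence $\bfJ_{g,\bT}(u)=0$, and Proposition \ref{p:stab}(2) applies.

Conversely, suppose that the triple is reduced uniformly Ding stable. Let $\cF$ be the filtration of a weakly special $\bT$-equivariant test configuration with $\bfD_g(\cF)=0$. Then $\bfJ_{g,\bT}(\cF)=0$. Since $\bar\alpha$ is interior to $P$, the continuous function \eqref{e:twist} of $\eta$ is proper. So $\bfJ_g(\cF_\eta)=0$ for some $\eta$, which means that $\Dh_{\cF_\eta}$ is supported on $\la=\kappa$, where $\kappa=\la_{\max}(\cF_\eta)$.

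Suppose that a nonzero $f\in\gr_\cF R_k$ had $\cF_\eta$-weight $k(\kappa-\delta)$ with $\delta>0$. The central fibre is reduced, so $f$ is nonzero on one of its $n$-dimensional components. Then the subspaces $f^j\gr_\cF R_{jk}\subset\gr_\cF R_{2jk}$ have dimension at least a positive constant times $j^n$, and their weights are at most $2jk(\kappa-\delta/2)$. This contradicts the description of the support. So $\cF$ is a translation of a twist of the trivial filtration, and the test configuration is a product.
\end{proof}

\section{The two-step degeneration}\label{s:deg}

\subsection{The minimizer of \texorpdfstring{$\tbeta$}{beta}}

In this subsection the torus acting on $X$ is trivial. We need the following a priori bound (compare \cite[Section 4]{HL24}).

\begin{lem}\label{l:proper}
Every valuation $v$ with $A(v)<\infty$ satisfies $\tbeta(v)\ge A(v)-1-n\log(1+A(v)/a)$.
\end{lem}

\begin{proof}
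Let $p=\lfloor A(v)/a\rfloor+1$, and choose $s\in R_r$ with $v(s)=0$. By \eqref{e:alpha}, we have $v\le pk$ on the nonzero elements of the subspace $s^{(p-1)k/r}R_k\subset R_{pk}$. Thus $\Dh_{v,pk}([0,1])\ge N_k/N_{pk}$. Letting $k\to\infty$ gives $\int e^{-\la}\,d\Dh_v\ge e^{-1}p^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fg}]
\emph{Existence and finite generation.} By Lemma \ref{l:proper}, there is a constant $\Lambda$ such that $A(v)+1\le\Lambda$ whenever $\tbeta(v)\le0$. Put $b=2\Lambda/a$, choose a positive rational $c\le\min\{a/2,e^{-b}\}$, and let $d$ be given by Theorem \ref{t:dom}.

Given $v$ with $\tbeta(v)\le0$, apply that theorem to $\cF=v+1$. The resulting special valuation $u$ has $A(u)\le2\Lambda$. By \eqref{e:alpha}, both $\Dh_u$ and $\Dh_\cF$ are supported in $[0,b]$. Let $Q_u,Q_\cF\in(0,1]$ be the integrals of $e^{-\la}$ against these measures. The function $-e^{-\la}-c\la$ is nondecreasing on $[0,b]$, so domination gives $Q_\cF-Q_u\ge c(\bfE(u)-\bfE(\cF))\ge0$. Hence
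\[
\log Q_\cF-\log Q_u\ge Q_\cF-Q_u\ge c\big(\bfE(u)-\bfE(\cF)\big)\ge A(u)-\bfL(\cF)\ge A(u)-A(v)-1 .
\]
This says that $\tbeta(u)\le\tbeta(v)$.

So there is a minimizing sequence of special valuations $u_{\zeta_j}$, generated in degree $d$, with $\zeta_j\in[0,db]^{N_d}$. After passing to a subsequence, they have the same type and $\zeta_j\to\zeta$. The value of $\tbeta$ depends only on the type and on the point of its cone, and it is continuous on the cone. By Lemma \ref{l:cone}, $u_\zeta$ is then a special valuation that minimizes $\tbeta$. From now on we denote it by $u=v+\tau$, and we put $(X_0,\Delta_0,\xi_v)=(X_u,\Delta_u,\xi_u)$, with torus $\bT_u$.

\smallskip
\noindent\emph{Semistability.} Let $w$ be a $\bT_u$-invariant integral special valuation of $(X_0,\Delta_0)$. By Lemma \ref{l:compose} and \eqref{e:xi},
\[
\tbeta(u^\eps)=A(u)+\eps A(w)+\log\int e^{-\langle\alpha,\xi_v\rangle-\kappa-\eps\la}\,d\Dh_w
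\]
for small $\eps>0$. At $\eps=0$, the right side equals $\tbeta(u)$ and has derivative $\beta_g(w)$. So $\beta_g(w)\ge0$. By Proposition \ref{p:stab}(1), $\bfD_g\ge0$ on all $\bT_u$-invariant filtrations of $(X_0,\Delta_0)$. In particular the triple is K-semistable.

\smallskip
\noindent\emph{Uniqueness.} We use the initial term degeneration of \cite{HL24}. Let $w\ge1$ be a shifted valuation that also minimizes $\tbeta$. Define a $\bT_u$-invariant filtration $\cG$ of $\gr_uR$ by letting $\{\cG\ge\la\}$ be the span of the initial forms of the elements of $\{w\ge\la\}$. If $(s_i)$ is a basis of $R_m$ compatible with both $u$ and $w$, then $(\bar s_i)$ is compatible with $\cG$ and $\cG(\bar s_i)=w(s_i)$.

We claim that $\bfL(\cG)\le A(w)$. Let $m$ be sufficiently divisible, and put $\chi_i=\lfloor w(s_i)\rfloor$ and $q=\prod\chi_i$. Apply Section \ref{ss:cones} in degree $m$ to the basis $(s_i)$. An integral point in the relative interior of the cone of $u$ degenerates $\Spec R^{(m)}$ to $\Spec\gr_uR^{(m)}$, as klt pairs, and takes each $s_i$ to $\bar s_i$. The ideal generated by the $s_i^{q/\chi_i}$ has log canonical threshold at most $A(w)/q$. By (B1), so does the ideal generated by the $\bar s_i^{\,q/\chi_i}$. Hence there is a shifted valuation $w'$ on $X_0$ with $A(w')\le A(w)$ and $w'(\bar s_i)\ge\chi_i$ for all $i$. This gives $\bfL_m(\cG)\le A(w)+\frac1m$, and the claim follows.

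Let $\mu$ be the image of $\Dh_\cG$ under $(\alpha,\la)\mapsto(x,y)=(\langle\alpha,\xi_v\rangle+\kappa,\la)$. It is the limit distribution of the points $\frac1m(u(s_i),w(s_i))$. Let $\nu$ be the probability measure proportional to $e^{-x}\mu$. The claim and the inequality $\bfD_g(\cG)\ge0$ give $A(w)\ge\int y\,d\nu$. Differentiating $\tbeta(tu)$ at its minimum $t=1$ gives $A(u)=\int x\,d\nu$. Therefore
\[
0=\tbeta(w)-\tbeta(u)\ge\log\int e^{x-y}\,d\nu-\int(x-y)\,d\nu .
\]
By the equality case of Jensen's inequality, $x-y$ is constant $\mu$-almost everywhere. After translating $w$, we may assume that $\mu$ is supported on the diagonal.

We finish with the counting argument from the proof of \cite[Lemma 3.16]{BLXZ23}. Suppose that $w(f)>u(f)$ for some $f\in R_k$; the opposite case is symmetric. As $u$ and $w$ are linearly bounded, there is a $p$ such that $w-u\ge j$ on $f^{pj}R_{jk}\subset R_{(p+1)jk}$ for all $j$. In the same degree, $w-u<j$ on the nonzero elements of the span of those $s_i$ with $w(s_i)-u(s_i)<j$. These two subspaces meet only in zero, so at least $N_{jk}$ of the $s_i$ satisfy $w(s_i)-u(s_i)\ge j$. Then $\mu$ gives mass at least $(p+1)^{-n}$ to the set $y-x\ge\frac1{(p+1)k}$, a contradiction. Hence $w=u$, and $v$ is the only minimizing valuation.
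\end{proof}

\subsection{The polystable degeneration}

We enlarge the torus as far as possible, in the manner of \cite{LWX21}.

\begin{proof}[Proof of Theorem \ref{t:main}]
The first step is the degeneration to the K-semistable triple $(X_0,\Delta_0,\xi_v)$ of Theorem \ref{t:fg}. Denote its torus by $\bT$. Consider the $\bT$-invariant rational special valuations $u$ of $(X_0,\Delta_0)$ with $\beta_g(u)=0$; the trivial valuation is one of them. Choose one, which we may take to be integral, for which the automorphism group of the central fibre has the largest rank. Its test configuration is the second step. Let $(Y,\Delta_Y)$ be the central fibre, let $\xi_Y$ be the vector induced by $\xi_v$, and let $\bT'\supset\bT_u$ be a maximal torus of $\Aut(Y,\Delta_Y)$.

Let $w$ be a $\bT'$-invariant integral special valuation of $(Y,\Delta_Y)$. For small rational $\eps>0$, Lemma \ref{l:compose} and the semistability of $X_0$ give
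\[
0\le\beta_g(u^\eps)=\beta_g(u)+\eps\beta_g(w)=\eps\beta_g(w).
\]
If $\beta_g(w)=0$, then $u^\eps$ is among the valuations considered above, and it has the same central fibre as $w$. By the choice of $u$, the torus $\bT'_w\supset\bT'$ acting on this central fibre equals $\bT'$. By \eqref{e:xi}, $w$ is then a translation of a twist of the trivial filtration, so $\bfJ_{g,\bT'}(w)=0$.

Proposition \ref{p:stab}(2) now shows that $(Y,\Delta_Y,\xi_Y)$, with the torus $\bT'$, is reduced uniformly Ding stable. It is K-polystable by Theorem \ref{t:ytd}. When $\bk=\bC$, it carries a K\"ahler--Ricci soliton by Theorem \ref{t:HL}.
\end{proof}

\end{document}
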